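# Compactified imaginary Liouville theory at every coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guillarmou, Kupiainen and Rhodes constructed compactified imaginary Liouville theory and proved Segal's gluing axioms for rational $\beta^2<2$ and electric charges $\alpha>\beta/2-2/\beta$. They expected an extension to $\beta^2<4$ after further renormalisation. We construct the theory for every rational $\beta^2>0$ and all charges $\alpha>-2/\beta$, with Wick ordering as the only renormalisation, and prove conformal covariance and Segal's axioms in every genus. The original $L^2$ state space suffices exactly when $\beta^2<3$. For general $\beta$ we construct a Hilbert space of generalised boundary functionals on which gluing holds and every bordism acts by a trace class operator.

## 1. Introduction

Compactified imaginary Liouville theory is the path integral over maps $\phi:\Sigma\to\mathbb R/2\pi R\mathbb Z$ with action
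$$\frac1{4\pi}\int_\Sigma\big(|d\phi|^2+iQK_g\phi\big)\,dv_g+\mu\int_\Sigma e^{i\beta\phi}\,dv_g ,$$
where $K_g$ is the scalar curvature. Throughout,
$$\beta,R>0,\qquad Q=\frac\beta2-\frac2\beta,\qquad \beta R\in\mathbb Z,\qquad QR\in\mathbb Z,\qquad \mu\in\mathbb C. \tag{1}$$
A suitable $R$ exists exactly when $\beta^2$ is rational. The central charge is $\mathbf c=1-6Q^2$.

### 1.1 Previous results

Guillarmou, Kupiainen and Rhodes [GKR, Theorem 2.1] assume $\beta^2<2$ and electric charges $\alpha_j>Q$. They construct the correlation functions, prove their covariance, and prove the gluing axioms of Segal [S] on an $L^2$ space $\mathcal H$. They also express the three-point function as a Dotsenko–Fateev integral, which the published version evaluates using [N].

Xiao and Xie treated Neumann boundaries [XX1], and Segal's semigroup and the Ward identities [XX2]. Yao [Y] treated higher rank. These works keep the restriction $\beta^2<2$ or its analogue, which is the range where imaginary Gaussian multiplicative chaos exists. I know of no gluing theorem for this model outside that range.

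The restriction forces $\mathbf c<-2$. Under the conjectured correspondence $\sqrt q=-2\cos(\pi\beta^2/4)$ it excludes the Potts models with $q>0$, including percolation ($\beta^2=8/3$) and Ising ($\beta^2=3$). The extension to $\beta^2<4$ is posed as an open problem in [GKR, §2], where sine-Gordon type renormalisations are expected to be necessary.

### 1.2 Setting

A *surface* is a compact oriented Riemannian surface $(\Sigma,g)$, possibly disconnected, with the following data.

* Each of its $b\ge0$ boundary circles is parametrised by $\mathbb T=\mathbb R/2\pi\mathbb Z$ and has a flat collar $[0,\ell]\times\mathbb T$. It is outgoing or incoming according to the orientation of its parametrisation.
* It has distinct interior marked points $z_j$, each with a tangent direction $v_j$, a magnetic charge $m_j\in\mathbb Z$, and an electric charge $\alpha_j\in R^{-1}\mathbb Z$ such that
$$\alpha_j>-2/\beta. \tag{2}$$

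Gluing identifies an outgoing circle with an incoming one. We write $Y_t=[0,t]\times\mathbb T$ for the flat cylinder.

A boundary field is
$$\varphi(\theta)=c+kR\theta+\sum_{n\ge1}n^{-1/2}\operatorname{Re}(\zeta_ne^{in\theta}).$$
We give $c\in\mathbb R/2\pi R\mathbb Z$ the measure $dc/(\sqrt2\pi)$ and $k\in\mathbb Z$ counting measure. The real and imaginary parts of the $\zeta_n$ are independent standard Gaussians. Let $\mathcal H$ be the resulting $L^2$ space, with Hermitian product $\langle\cdot,\cdot\rangle$ and *bilinear* pairing $(F,F')=\int FF'$. Put
$$P=-i\partial_c,\qquad H_0=\tfrac12P^2+\tfrac12R^2k^2+\sum_{n\ge1}n\,\mathcal N_n-\tfrac1{12},\qquad U_t=e^{-tH_0},$$
where $\mathcal N_n$ is the Ornstein–Uhlenbeck number operator in $\zeta_n$.

Let $\mathcal H_b^-$ be the Fréchet space of formal eigenfunction series $\psi$ in $b$ boundary fields such that $\|U_\delta^{\otimes b}\psi\|<\infty$ for all $\delta>0$. In particular $\mathcal H_0^-=\mathbb C$.

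Section 2 recalls the free path integral $Z_\Sigma[\,\cdot\,]$, the curvature factor $\Gamma$, and the Wick-ordered exponentials $V^r_\alpha$ at scale $r$. Let $\Sigma^{\delta,r}$ be the set of points at distance $>\delta$ from $\partial\Sigma$ and $>3r$ from the marked points. The regularised amplitude is
$$A_\Sigma^{\delta,r}=Z_\Sigma\Big[\Gamma\,\prod_jV^r_{\alpha_j}(z_j)\,\exp\Big(-\mu\int_{\Sigma^{\delta,r}}V^r_\beta\,dv_g\Big)\Big]\in\mathcal H^{\otimes b}.$$

### 1.3 Results

**Theorem 1.** Assume (1) and (2), with no upper bound on $\beta$.

**(a) Existence.** The limit $A_\Sigma=\lim_{\delta\to0}\lim_{r\to0}A_\Sigma^{\delta,r}$ exists in $\mathcal H_b^-$. For closed $\Sigma$ it is a number, the correlation function. If $\beta^2<2$ and all $\alpha_j>Q$, it is the amplitude of [GKR], in the normalisation of §2.

**(b) Covariance.** $A_\Sigma$ is invariant under orientation-preserving diffeomorphisms transporting all the data. Rotating $v_j$ by an angle $\theta$ multiplies it by $e^{iR(\alpha_j-Q)m_j\theta}$. If $\rho$ is smooth and vanishes near $\partial\Sigma$, then
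$$A_{\Sigma,e^\rho g}=\exp\Big(\frac{\mathbf c}{96\pi}\int(|d\rho|^2+2K_g\rho)\,dv_g-\sum_j\Delta_j\rho(z_j)\Big)A_{\Sigma,g},$$
where $\Delta_j=\frac{\alpha_j}2\big(\frac{\alpha_j}2-Q\big)+\frac{m_j^2R^2}4$.

**(c) Segal's axioms.** There is a separable Hilbert space $\mathcal F$, independent of $\Sigma$, continuously embedded in $\mathcal H_1^-$ and containing the eigenvectors of $H_0$, with the following properties.

* The limit $B(\psi,\psi')=\lim_{\delta\to0}(U_\delta\psi,U_\delta\psi')$ exists for all $\psi,\psi'\in\mathcal F$. It is a nondegenerate symmetric Hilbert–Schmidt bilinear form.
* Every $A_\Sigma$ belongs to the Hilbert tensor product $\mathcal F^{\otimes b}$.
* If $\Sigma^\#$ is obtained by gluing circles $l,l'$ of $\Sigma$, on the same or different components, then
$$A_{\Sigma^\#}=B_{ll'}A_\Sigma ,$$
where $B_{ll'}$ contracts the factors $l,l'$ with $B$.

The next theorem says exactly when the state space has to change, and shows that (2) is sharp for electric operators.

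**Theorem 2.**

**(a)** If $\beta^2<3$, the limit in Theorem 1(a) holds in $\mathcal H^{\otimes b}$, and gluing is given by the pairing $(\cdot,\cdot)$, as in [GKR].

**(b)** If $\beta^2\ge3$ and $\mu\ne0$, then $A_{Y_t}\notin\mathcal H^{\otimes2}$ for every $t>0$.

**(c)** Let $\Sigma$ be a sphere with all $m_j=0$, such that $(2Q-\sum_j\alpha_j)/\beta$ is a positive integer. If $\mu\ne0$ and some $\alpha_j\le-2/\beta$, the regularised correlation function diverges.

**Corollary 3.** Contracting the incoming factors with $B$ assigns to each surface a trace class operator between tensor powers of $\mathcal F$, and gluing becomes composition and trace. The operator $T_t$ of $Y_t$ has the same nonzero eigenvalues as $U_t$, with the same algebraic multiplicities. If $\mu\ne0$, it has a nontrivial Jordan block.

The space $\mathcal F$ depends on auxiliary weights. The amplitudes and the formula for $B$ do not. We do not construct $e^{i\beta\phi}$ as a random distribution for $\beta^2\ge2$.

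### 1.4 Method and credit

On a closed surface, charge neutrality selects one term of the expansion in $\mu$, and its screening charges repel each other. This is classical [DF] and is used rigorously on the sphere in [GKR, §7] and [C]. The main new content here is Theorem 1(c) and Theorem 2(a),(b).

On a surface with boundary every order in $\mu$ contributes. A screening charge at distance $d$ from the boundary contributes $d^{-\beta^2/2}$ to the norm, which is not integrable for $\beta^2\ge2$. We therefore cut each configuration along a circle in a strip containing no charges. With $n$ charges nearby, there is such a strip of width of order $1/n$, and cutting there costs $e^{O(n\log n)}$. The same charges force a large electric flux on one side of the cut, and the resulting gain exceeds this cost.

The final assembly of $\mathcal F$ is a version of Mackey's countability argument. Theorem 2(a) adapts Onsager's inequality and the nearest-neighbour method of Gunson and Panta [GP]; see also [JSW]. Discrete spectrum and Jordan blocks were announced for $\beta^2<2$ in [GKR].

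## 2. The free theory

We quote the following facts from [GKR], with the numbering of the arXiv version; see also [XX1, XX2]. They involve neither $\beta$ nor $\mu$, and require of $Q$ only that $QR\in\mathbb Z$. Disconnected surfaces are treated by tensor products.

**(F1) The compactified boson** [GKR, §§6.1–6.2, 8.4, 8.6]. For connected $\Sigma$ with boundary, $Z_\Sigma[F]$ is the following function of the boundary fields:
$$Z_\Sigma[F]=\sum_hw_h\,\mathbb E\,F(h+X).$$
Here $X$ is the Dirichlet free field, with covariance $G(y,y')\sim-\log d(y,y')$. The sum is over the circle-valued harmonic maps $h$ with the given boundary values and with $h-m_jR\arg(\cdot-z_j)$ regular at $z_j$. The summable weights $w_h>0$ equal $(\det\Delta_g)^{-1/2}$ times the exponential of $-1/4\pi$ times the renormalised Dirichlet energy of $h$. This is the formula of [GKR] after a Cameron–Martin shift to harmonic representatives.

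Let $\omega_l$ be the harmonic function equal to $1$ on the $l$-th circle and $0$ on the others, and put $\omega_s=\sum_ls_l\omega_l$. Shifting the boundary zero modes by $s\in\mathbb R^b$ replaces $h$ by $h+\omega_s$. Since the energy is quadratic,
$$w_{h+\omega_s}=w_h\exp\big(-\ell_h(s)-\tfrac1{4\pi}\|d\omega_s\|_2^2\big) \tag{3}$$
for a real linear form $\ell_h$.

For closed connected $\Sigma$, the field $X$ has zero average and $(\det\Delta_g)^{-1/2}$ is replaced by $\frac1{2\pi}(v_g(\Sigma)/\det'\Delta_g)^{1/2}$. The symbol $\sum_h$ then includes the Lebesgue integral over the additive constant in $h$. The sum is empty unless $\sum_jm_j=0$. Our factor $1/2\pi$, together with the factor in the measure of $c$, absorbs the gluing constants of [GKR].

**(F2) Free gluing** [GKR, Propositions 8.16, 8.17 and §8.7]. We have $Z_\Sigma[1]\in\mathcal H^{\otimes b}$. If $\Sigma$ is obtained by gluing $\Sigma'$ to $\Sigma''$ along some circles, and $F',F''$ are bounded, then $Z_\Sigma[F'F'']$ is the contraction of $Z_{\Sigma'}[F']$ with $Z_{\Sigma''}[F'']$ by $(\cdot,\cdot)$ along those circles. Reversing the orientation and negating the $m_j$ leaves $Z_\Sigma$ unchanged. By Mehler's formula, $Z_{Y_t}[1]$ is the kernel of $U_t$.

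**(F3) The curvature factor** [GKR, §§4, 8.3 and the proof of Corollary 6.9]. The factor $\Gamma(\phi)=\exp\big(-\frac{iQ}{4\pi}\int^{\rm reg}K_g\phi\,dv_g\big)$ is a functional of the circle-valued field, of modulus one. It is diffeomorphism invariant, multiplicative under gluing, and equal to $1$ on $Y_t$. For single-valued $f$,
$$\Gamma(\phi+f)=\Gamma(\phi)\,e^{-\frac{iQ}{4\pi}\int K_gf\,dv_g}.$$
Rotating $v_j$ by $\theta$ multiplies $\Gamma$ by $e^{-iQRm_j\theta}$.

**(F4) Weyl transformations** [GKR, Polyakov's formula and Lemmas 3.11, 4.3, 4.10, 8.2, 8.6]. Let $\rho$ vanish near $\partial\Sigma$. Replacing $g$ by $e^\rho g$ leaves $\Gamma(h)$ unchanged for harmonic $h$, and multiplies $w_h$ by
$$\exp\Big(\frac1{96\pi}\int(|d\rho|^2+2K_g\rho)\,dv_g-\frac{R^2}4\sum_jm_j^2\rho(z_j)\Big).$$

**Vertex operators.** Let $\phi_r(y)$ be the average of a local real lift of $\phi$ over the geodesic circle of radius $r$ about $y$. At $z_j$ we average $\phi-m_jR\vartheta_j$ instead, where the polar angle $\vartheta_j$ vanishes on the geodesic arriving at $z_j$ in direction $v_j$. Set
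$$V^r_\alpha(y)=r^{-\alpha^2/2}e^{i\alpha\phi_r(y)},\qquad h(z_j)=\lim_{r\to0}h_r(z_j).$$
With $W(y)=\lim_{y'\to y}\big(G(y,y')+\log d(y,y')\big)$, one has $\operatorname{Var}X_r(y)=-\log r+W(y)+o(1)$, locally uniformly in the interior.

## 3. Construction and covariance

### 3.1 Free amplitudes with screening charges

A *configuration* $x=(x_1,\dots,x_N)$, $N\ge0$, consists of distinct unmarked interior points. Define
$$I^r_\Sigma(x)=Z_\Sigma\Big[\Gamma\prod_jV^r_{\alpha_j}(z_j)\prod_iV^r_\beta(x_i)\Big],\qquad \sigma_x=\beta\sum_i\delta_{x_i}+\sum_j\alpha_j\delta_{z_j}-\frac Q{4\pi}K_g\,dv_g .$$
Let $\mathcal E(\sigma)=\iint G\,d\sigma\,d\sigma$, with $G(y,y)$ replaced by $W(y)$ at atoms. Gaussian integration shows that $I^r_\Sigma(x)$ converges as $r\to0$ to
$$I_\Sigma(x)=e^{-\mathcal E(\sigma_x)/2}\sum_hw_h\Theta_x(h),\qquad \Theta_x(h)=\Gamma(h)\prod_je^{i\alpha_jh(z_j)}\prod_ie^{i\beta h(x_i)}. \tag{4}$$
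The convergence is dominated by a multiple of $Z_\Sigma[1]$, so it holds in $\mathcal H^{\otimes b}$. Hence (F2) and (F3) give
$$I_\Sigma(x'\cup x'')=\text{the contraction of }I_{\Sigma'}(x')\text{ with }I_{\Sigma''}(x''). \tag{5}$$
In particular $U_\eta^{\otimes b}I_\Sigma(x)=I_{\Sigma_\eta}(x)$, where $\Sigma_\eta$ is $\Sigma$ with a copy of $Y_\eta$ attached to each boundary circle.

A *bounded family* consists of surfaces obtained from one connected surface with boundary by attaching flat cylinders of bounded lengths. Put
$$d_*(y)=\min\big(1,d(y,\partial\Sigma)\big),\qquad u(y)=\prod_j\min\big(1,d(y,z_j)\big)^{\min(\beta\alpha_j,0)}.$$
By (2), $\int u\,dv_g$ is bounded on such a family. Write $P_l$ for $P$ acting in the $l$-th factor.

**Lemma 4 (flux estimate).** Uniformly on a bounded family, for all configurations $x$ and all $s\in[0,\infty)^b$,
$$\big\|e^{-\sum_ls_lP_l}I_\Sigma(x)\big\|\le C^{N+1}e^{C|s|^2}\prod_{i=1}^Nu(x_i)\,d_*(x_i)^{-\beta^2/2}\,e^{-\beta\omega_s(x_i)} .$$

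*Proof.* Domain monotonicity, applied to a surface containing the whole family and to a small geodesic disc about $y$, gives
$$0\le G(y,y')\le C+\log^+\frac1{d(y,y')},\qquad W(y)\ge\log d_*(y)-C .$$
The terms $\beta^2G(x_i,x_{i'})$ in $\mathcal E(\sigma_x)$ are nonnegative and can be dropped. Bounding the other terms gives
$$e^{-\mathcal E(\sigma_x)/2}\le C^{N+1}\prod_iu(x_i)\,d_*(x_i)^{-\beta^2/2}. \tag{6}$$

Now fix all boundary variables except the zero modes $c=(c_1,\dots,c_b)$. By (3) and (F3), for real $s$,
$$I_\Sigma(x)(c+s)=\exp\Big(-\tfrac12\mathcal E(\sigma_x)+i\!\int\!\omega_s\,d\sigma_x-\tfrac1{4\pi}\|d\omega_s\|_2^2\Big)\sum_hw_h\Theta_x(h)e^{-\ell_h(s)} .$$
The series converges absolutely for every real $s$. The right side therefore extends to an entire function of $s$, which is $2\pi R$-periodic in each variable. Replacing $s$ by $is$ multiplies the Fourier mode $e^{ia\cdot c}$ by $e^{-a\cdot s}$. Thus, pointwise,
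$$\big|e^{-\sum s_lP_l}I_\Sigma(x)\big|\le\exp\Big(-\tfrac12\mathcal E(\sigma_x)-\!\int\!\omega_s\,d\sigma_x+\tfrac1{4\pi}\|d\omega_s\|_2^2\Big)\,Z_\Sigma[1].$$
Since $0\le\omega_l\le1$, we have $\int\omega_s\,d\sigma_x\ge\beta\sum_i\omega_s(x_i)-C|s|$. By Dirichlet's principle, attaching cylinders does not increase $\|d\omega_s\|_2^2$, so this is at most $C|s|^2$. Finally $\|Z_\Sigma[1]\|$ is bounded on the family, by (F2) and $\|U_t\|=e^{t/12}$. Combining these bounds with (6) proves the lemma. ∎

### 3.2 Proof of Theorem 1(a)

Write
$$\int\mathcal Dx\,F(x)=\sum_{N\ge0}\frac{(-\mu)^N}{N!}\int_{\Sigma^N}F(x)\,dv_g^{\otimes N}.$$
This measure factorises when $\Sigma$ is partitioned into regions. The function $C^N\prod_iu(x_i)$ is absolutely integrable for it, for every $C$. We may assume that $\Sigma$ is connected.

For fixed $r$ the potential is bounded, so
$$A^{\delta,r}_\Sigma=\int\mathcal Dx\,\mathbf 1_{\{x\subset\Sigma^{\delta,r}\}}I_\Sigma^r(x).$$

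Suppose $b>0$. The covariances of circle averages are nonnegative. For $y\in\Sigma^{\delta,r}$ and small $r$, we also have
$$\operatorname{Var}X_r(y)\ge-\log r-C_\delta,\qquad \operatorname{Cov}\big(X_r(y),X_r(z_j)\big)\le C+\log^+\frac1{d(y,z_j)}.$$
As in (6), this gives $\|I^r_\Sigma(x)\|\le C_\delta^{N+1}\prod_iu(x_i)$. By dominated convergence, in $\mathcal H^{\otimes b}$,
$$A_\Sigma^\delta:=\lim_{r\to0}A_\Sigma^{\delta,r}=\int\mathcal Dx\,\mathbf 1_{\{d(x_i,\partial\Sigma)>\delta\ \forall i\}}\,I_\Sigma(x).$$
Lemma 4 on $\Sigma_\eta$ gives $\|U_\eta^{\otimes b}I_\Sigma(x)\|\le C_\eta^{N+1}\prod_iu(x_i)$ for all $x$. Hence $A_\Sigma^\delta$ converges in $\mathcal H_b^-$ to
$$A_\Sigma=\int\mathcal Dx\,I_\Sigma(x). \tag{7}$$

Suppose $b=0$. The integral over the additive constant makes $I_\Sigma^r(x)$ and $I_\Sigma(x)$ vanish unless
$$\sigma_x(\Sigma)=\beta N+\sum_j\alpha_j-Q\chi(\Sigma)=0. \tag{8}$$
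So at most one $N$ contributes. Since $G$ is bounded below, the same domination applies for this $N$, and (7) holds as one absolutely convergent integral. On the sphere with three marked points it is the Dotsenko–Fateev integral of [GKR, §7].

When $\beta^2<2$ and $\alpha_j>Q$, the amplitudes of [GKR] contain the exponential of an imaginary chaos integral. That integral has exponential moments [GKR, Proposition 5.2], so the exponential may be expanded. The moment formula for imaginary chaos (see [JSW] or [GKR, §7]) then gives (7). ∎

### 3.3 Proof of Theorem 1(b)

Diffeomorphism invariance follows from (4) and (7). Rotating $v_j$ by $\theta$ adds $m_jR\theta$ to $h(z_j)$, which together with (F3) gives the spin.

Under $g\to e^\rho g$, the function $W$ gains $\rho/2$ and $\sigma_x$ gains $-\frac Q{4\pi}\Delta_g\rho\,dv_g$, where $\Delta_g\ge0$. On a closed surface the Green function also changes by terms $f(y)+f(y')$, which drop out by (8). Therefore $\mathcal E(\sigma_x)$ gains
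$$-Q\int\rho\,d\sigma_x+\frac{Q^2}{8\pi}\int|d\rho|^2dv_g+\frac{\beta^2}2\sum_i\rho(x_i)+\frac12\sum_j\alpha_j^2\rho(z_j).$$
With (F4), this shows that $I_\Sigma(x)$ is multiplied by the factor in Theorem 1(b) and by $\prod_ie^{-\frac\beta2(\frac\beta2-Q)\rho(x_i)}$. Since $\frac\beta2(\frac\beta2-Q)=1$, this product cancels the change of volume in (7). ∎

## 4. Gluing

### 4.1 Cutting through an empty strip

Fix $\varepsilon>0$. Consider a flat collar $0\le t\le20\varepsilon$ without marked points, where $t$ is the distance to its boundary circle. Call $\{8\varepsilon<t<11\varepsilon\}$ the *window*.

A *label* is a triple of integers $\nu=(p,q,k)$ with $p,q\ge0$ and $1\le k\le n+1$, where $n=p+q$. Divide $\{9\varepsilon<t<10\varepsilon\}$ into $n+1$ equal strips $S_1,\dots,S_{n+1}$, in order of increasing $t$, and cut along the middle circle of $S_k$. The cylinder between $t=0$ and the cut is the *outer part*. The rest of the surface is the *inner part*. We impose one condition on each part.

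* **Outer condition $O_\nu$.** The outer part has exactly $p$ points in the window, at least one in each of $S_1,\dots,S_{k-1}$, and none in $S_k$.
* **Inner condition $N_\nu$.** The inner part has exactly $q$ points in the window, and none in $S_k$.

If a configuration has $n$ points in the window, one of the $n+1$ strips is empty. The first empty strip determines $k$, and then $p$ and $q$. Hence, for almost every configuration,
$$\sum_\nu\mathbf 1_{O_\nu}\mathbf 1_{N_\nu}=1. \tag{9}$$

Define bounded functions of $P$, an inner weight $D_\nu$ and an outer weight $D_\nu'$, by
$$D_\nu=\begin{cases}e^{n^{3/2}}&\text{on }\{P\le\beta(q-p)/2\},\\ e^{-n^{3/2}}&\text{otherwise},\end{cases}\qquad D'_\nu=\begin{cases}e^{n^{3/2}}&\text{on }\{P<\beta(p-q)/2\},\\ e^{-n^{3/2}}&\text{otherwise}.\end{cases}$$
The bilinear pairing couples $P=a$ only with $P=-a$, so
$$(D_\nu F,D'_\nu F')=(F,F'). \tag{10}$$

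The next lemma shows that after weighting, both sides of the cut are small.

**Lemma 5.** Let $S$ range over a bounded family whose $l$-th boundary circle has a flat collar of fixed width $9\varepsilon_l$. Let $0\le n_l'\le n_l$ be integers. Assume, for each $l$:

1. $D_l$ is a function of $P_l$ with $0\le D_l\le e^{n_l^{3/2}}$, and $D_l\le e^{-n_l^{3/2}}$ on $\{P_l>\beta(n_l'-n_l/2)\}$.
2. There are $n_l'$ points of $x$ at distance between $\varepsilon_l/(2n_l+2)$ and $2\varepsilon_l$ from the $l$-th circle, and all its other points are at distance at least $\varepsilon_l$ from that circle.

Then, with $C$ independent of $S$, $x$ and the integers $n_l,n_l'$,
$$\|D_1\cdots D_b\,I_S(x)\|\le C^{N+1}\prod_le^{-n_l^{3/2}/2}\prod_iu(x_i).$$

*Proof.* For $L\subset\{1,\dots,b\}$, let $\Pi_L$ project onto the subspace where $P_l\le\beta(n'_l-n_l/2)$ holds exactly for $l\in L$. These $2^b$ projections sum to the identity. Put $s_l=8\sqrt{n_l}/\beta$ for $l\in L$, and $s_l=0$ otherwise. Then
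$$\|\Pi_LI_S(x)\|\le e^{\sum_l\beta s_l(n_l'-n_l/2)}\,\big\|e^{-\sum_ls_lP_l}I_S(x)\big\| .$$
Comparison with the linear function on the collar gives $\omega_l\ge1-\frac29>\frac34$ within distance $2\varepsilon_l$ of the $l$-th circle. Hence $\sum_i\omega_s(x_i)\ge\frac34\sum_ls_ln'_l$. For $l\in L$,
$$\beta s_l\big(n_l'-\tfrac12n_l-\tfrac34n_l'\big)\le-\tfrac14\beta s_ln_l=-2n_l^{3/2}.$$
Also $|s|^2\le C\sum_ln_l$, and assumption 2 gives
$$\prod_id_*(x_i)^{-\beta^2/2}\le C^N\prod_l(n_l+1)^{\beta^2n_l/2}.$$
On the range of $\Pi_L$, the weight $D_l$ is at most $e^{n_l^{3/2}}$ if $l\in L$ and at most $e^{-n_l^{3/2}}$ if $l\notin L$. Lemma 4 now yields
$$\|D_1\cdots D_b\,\Pi_LI_S(x)\|\le C^{N+1}\prod_le^{-n_l^{3/2}+Cn_l\log(n_l+2)}\prod_iu(x_i).$$
Sum over $L$ and use $Cn\log(n+2)\le\frac12n^{3/2}+C'$. ∎

The lemma applies to three kinds of boundary circle:

* the inner side of a cut, with condition $N_\nu$, weight $D_\nu$ and $n'=q$;
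* the outer side of a cut, with condition $O_\nu$, weight $D'_\nu$ and $n'=p$;
* a circle with an empty collar of fixed width, with weight $1$ and $n=n'=0$.

Its bound is absolutely $\mathcal Dx$-integrable. It is also summable over labels, because only $(n+1)^2$ labels have a given $n$.

### 4.2 Factorising the amplitudes

For $m\ge1$ use the scale $\varepsilon=2^{-m}$. Let $\mathcal L_m=\ell^2(\text{labels};\mathcal H)$, with pairing $(f,f')=\sum_\nu(f_\nu,f'_\nu)$. For $m=0$ use a single label, whose outer part is $Y_1$ with no points and weight $1$. Thus $\mathcal L_0=\mathcal H$.

We define three families of tensors. In each case, the component at given labels is obtained by integrating $I_S(x)$ against $\mathcal Dx$ under the stated conditions, and applying the weight at each cut. Lemma 5 shows that these components are square summable.

**Inner tensors.** Take $m\ge1$ so large that $\Sigma$ has disjoint flat collars of width $20\cdot2^{-m}$ without marked points. Cut each collar, let $S$ be the remaining inner surface, and impose the inner conditions. This defines $\widetilde A^m_\Sigma\in\mathcal L_m^{\otimes b}$. Closed components contribute their correlation functions as scalar factors.

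**Collar maps.** Let $S$ be an outer part, with its outer condition, and with an empty cylinder $Y_\delta$ attached at $t=0$, where $\delta>0$. The resulting tensor in $\mathcal H\otimes\mathcal L_m$ defines, through the pairing, a bounded map $J_{m,\delta}:\mathcal L_m\to\mathcal H$. By (5), $J_{m,\delta+\delta'}=U_{\delta'}J_{m,\delta}$. Hence
$$J_{m,\delta}=U_\delta J_m\quad\text{for a continuous map }J_m:\mathcal L_m\to\mathcal H_1^- .$$
Note that $J_0=U_1$. Cylinder amplitudes do not depend on orientation, so the same $J_m$ serves for incoming and outgoing circles.

**Connecting tensors.** For $0\le\delta\le1$, join outer parts of scales $m,m'$ at their circles $t=0$, with an empty cylinder of length $2\delta$ between them. Impose both outer conditions. This defines $C_\delta^{mm'}\in\mathcal L_m\otimes\mathcal L_{m'}$. The circles $t=0$ are now interior and the total length is bounded above and below. So Lemma 5 applies uniformly in $\delta\in[0,1]$, including $\delta=0$.

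**Lemma 6.** The following hold.

1. $A_\Sigma=J_m^{\otimes b}\widetilde A_\Sigma^m$.
2. $(U_\delta J_mf,U_\delta J_{m'}f')=(C_\delta^{mm'},f\otimes f')$ for $0<\delta\le1$.
3. $\sup_{0\le\delta\le1}\|C_\delta^{mm'}\|<\infty$, and $C_\delta^{mm'}\to C_0^{mm'}$ in norm as $\delta\to0$.
4. If $\Sigma^\#$ is obtained by gluing circles $l,l'$, then $\widetilde A^m_{\Sigma^\#}$ is the contraction of $\widetilde A^m_\Sigma$ with $C_0^{mm}$ in the factors $l,l'$.

*Proof.* For 1, write $U_\delta^{\otimes b}A_\Sigma=\int\mathcal Dx\,I_{\Sigma_\delta}(x)$, with $x\subset\Sigma$. This integral converges absolutely, so we may insert (9) in each collar and take the sum over labels outside. For fixed labels, the measure $\mathcal Dx$ and the conditions factorise between the inner and outer parts. The integrand factorises by (5). Inserting the weights by (10) gives $J_{m,\delta}^{\otimes b}\widetilde A^m_\Sigma$.

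Statement 2 follows from (5) for finitely supported $f,f'$, and in general by continuity.

For 3, fix the labels and the configurations in the two outer parts. By (5), the integrand is the contraction of two fixed elements of $\mathcal H^{\otimes2}$ through $U_{2\delta}$. It converges in $\mathcal H^{\otimes2}$ as $\delta\to0$, because $U_{2\delta}\to1$ strongly. Lemma 5 gives the uniform bound, and justifies dominated convergence over configurations and labels.

For 4, fix labels at the circles of $\Sigma^\#$. The integral defining that component of $\widetilde A^m_{\Sigma^\#}$ converges absolutely, by Lemma 5, or by §3.2 on closed components. Insert (9) in the two collars that were glued together. The two new cuts separate the surface into the inner surface of $\Sigma$ and the cylinder defining $C_0^{mm}$. Factorise as in the proof of 1. ∎

### 4.3 Proof of Theorem 1(c)

Put $\lambda_m=2^{-m}/M_m$, where
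$$M_m=1+\max_{m'\le m}\ \sup_{0\le\delta\le1}\|C_\delta^{mm'}\|+\max_{1\le k\le m+1}\|U_{1/k}J_m\| .$$
On the Hilbert direct sum $\mathcal L=\bigoplus_{m\ge0}\mathcal L_m$ define
$$J\big((f_m)_m\big)=\sum_m\lambda_mJ_mf_m .$$
For each $k$ we have $\lambda_m\|U_{1/k}J_m\|\le2^{-m}$ for all large $m$. Thus $J:\mathcal L\to\mathcal H_1^-$ is continuous. Let $\mathcal F$ be its range, normed so that $J:(\ker J)^\perp\to\mathcal F$ is unitary.

Each $J_m:\mathcal L_m\to\mathcal F$ is bounded. In particular $\mathcal F\supset U_1\mathcal H$, which contains the eigenvectors of $H_0$. Each $U_\delta:\mathcal F\to\mathcal H$ is bounded and injective, hence so are its Hilbert tensor powers. Therefore $\mathcal F^{\otimes b}$ embeds in $\mathcal H_b^-$, and Lemma 6(1) gives $A_\Sigma\in\mathcal F^{\otimes b}$.

By Lemma 6(2), the form $(U_\delta J\,\cdot\,,U_\delta J\,\cdot\,)$ is represented by the tensor with blocks $\lambda_m\lambda_{m'}C_\delta^{mm'}$. These blocks have norm at most $2^{-m-m'}$. By Lemma 6(3), the tensor converges in $\mathcal L\otimes\mathcal L$ as $\delta\to0$. Restricting to $(\ker J)^\perp$ shows that $(U_\delta\,\cdot\,,U_\delta\,\cdot\,)$ converges in Hilbert–Schmidt norm on $\mathcal F$. Its limit $B$ is symmetric and satisfies
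$$B(J_mf,J_{m'}f')=(C_0^{mm'},f\otimes f'). \tag{11}$$
It is nondegenerate, since $B(\psi,U_1f)=(U_1\psi,f)$ for all $f\in\mathcal H$.

As $B$ is Hilbert–Schmidt, $B_{ll'}:\mathcal F^{\otimes b}\to\mathcal F^{\otimes(b-2)}$ is bounded. By (11) and Lemma 6(1),(4),
$$B_{ll'}A_\Sigma=B_{ll'}J_m^{\otimes b}\widetilde A^m_\Sigma=J_m^{\otimes(b-2)}\widetilde A^m_{\Sigma^\#}=A_{\Sigma^\#}.\qquad\blacksquare$$

## 5. The sharp thresholds

Let $\Sigma$ be connected with boundary, and let $\widehat\Sigma$ be its double, with reflection $\iota$. Hats denote objects on $\widehat\Sigma$. Apply (F2) to $\Sigma$ and its mirror image, using the complex conjugate functional on the mirror, and let $r\to0$. This gives
$$\langle I_\Sigma(x),I_\Sigma(y)\rangle=e^{-\widehat{\mathcal E}(\sigma_x-\iota_*\sigma_y)/2}\sum_h\widehat w_h\,\Theta_x(h|_\Sigma)\,\overline{\Theta_y(h\circ\iota|_\Sigma)} . \tag{12}$$
The integral over the additive constant makes this vanish unless $x$ and $y$ have the same number $N$ of points.

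### Proof of Theorem 2(a)

List the points $x_i$ and $\iota y_i$ as $\xi_1,\dots,\xi_{2N}$, with signs $e_a=+1$ and $e_a=-1$ respectively. Extend $u$ by reflection. From (12),
$$|\langle I_\Sigma(x),I_\Sigma(y)\rangle|\le C^{N+1}\prod_au(\xi_a)\,\exp\Big(-\frac{\beta^2}2\sum_{a\ne a'}e_ae_{a'}\widehat G(\xi_a,\xi_{a'})\Big). \tag{13}$$

*Step 1: an electrostatic inequality.* Fix $r_0>0$ below the injectivity radius of $\widehat\Sigma$. Let $r_a$ be the minimum of $r_0$ and half the distance from $\xi_a$ to the nearest point of opposite sign.

Consider the geodesic disc of radius $r_a$ about $\xi_a$. Let $\pi_a$ be its harmonic measure seen from $\xi_a$. Let $G_a\ge0$ be its Dirichlet Green function with pole $\xi_a$, extended by zero, and let $\kappa_a\ge0$ be the mean of $G_a$ over $\widehat\Sigma$. Green's formula gives
$$\widehat G(\xi_a,\cdot)=\widehat G(\pi_a,\cdot)+G_a-\kappa_a .$$
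Applying this twice, for $a\neq a'$,
$$\widehat G(\xi_a,\xi_{a'})\ge\widehat G(\pi_a,\pi_{a'})-\kappa_a-\kappa_{a'}.$$
Equality holds when the signs are opposite, because the open discs are then disjoint. The kernel $\widehat G$ is positive semidefinite, and $e_a\sum_{a'\ne a}e_{a'}=-1$. Hence
$$\sum_{a\ne a'}e_ae_{a'}\widehat G(\xi_a,\xi_{a'})\ge\sum_a\big(2\kappa_a-\widehat G(\pi_a,\pi_a)\big)=\sum_a\big(\kappa_a-\widehat G(\xi_a,\pi_a)\big)\ge\sum_a(\log r_a-C).$$
So the right side of (13) is at most $C^{N+1}\prod_au(\xi_a)r_a^{-\beta^2/2}$.

*Step 2: integration.* Let $\eta>0$ be small, and let $\Omega_\eta\subset\Sigma$ be the $\eta$-neighbourhood of $\partial\Sigma$. The function $u$ is bounded there, uniformly in small $\eta$. Set
$$\tau(\eta)=\sup_{y\in\Sigma}\int_{\Omega_\eta}\frac{dv_g(x)}{d(x,\iota y)^{\beta^2/2}}+\Big(\iint_{\Omega_\eta^2}\frac{dv_g(x)\,dv_g(y)}{d(x,\iota y)^{\beta^2}}\Big)^{1/2}.$$
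In a collar, $d(x,\iota y)^2=(t+t')^2+(\theta-\theta')^2$ near its zero set, which has codimension three. Thus $\tau(\eta)\to0$ as $\eta\to0$ when $\beta^2<3$.

Call $\xi_a$ *active* if a point of opposite sign lies at distance less than $\eta$. Inactive points have $r_a\ge\eta/2$, so each integrates to at most a constant $C_\eta$.

Active points lie within $\eta$ of $\partial\Sigma$. Send each of them to its nearest point of opposite sign, which is also active. For almost every configuration, each component of the resulting graph is a two-cycle with trees attached. Fix such a graph on $k$ active points. Integrating the trees from their leaves, and then the two-cycles, gives at most $(C\tau(\eta))^k$.

There are at most $\binom{2N}kk^k$ choices of active set and graph. Using $k^k\le e^kk!$ and $(2N)!\le4^N(N!)^2$, we get
$$\sum_N\frac{|\mu|^{2N}}{(N!)^2}\iint_{\Sigma^N\times\Sigma^N}|\langle I_\Sigma(x),I_\Sigma(y)\rangle|\le C\sum_{k,k'\ge0}\big(C'\tau(\eta)\big)^k\frac{(C'C_\eta)^{k'}}{k'!},$$
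with $C'$ independent of $\eta$. This is finite for small $\eta$.

*Step 3: conclusion.* For $\delta'<\delta$, the norm $\|A^\delta_\Sigma-A_\Sigma^{\delta'}\|^2$ is at most the left side above, restricted to configurations with a point within $\delta$ of $\partial\Sigma$. It tends to zero by dominated convergence. So $A_\Sigma^\delta\to A_\Sigma$ in $\mathcal H^{\otimes b}$.

Now glue two surfaces along any number of circles. Both amplitudes lie in tensor powers of $\mathcal H$, where $U_\delta\to1$ strongly. Their contraction by $B$ therefore equals their contraction by $(\cdot,\cdot)$. For self-gluing, first cut off a collar and then glue the two pieces along two circles. This is the partial trace of a product of Hilbert–Schmidt operators, which is how self-gluing is understood in [GKR]. ∎

### Proof of Theorem 2(b)

Let $\Sigma$ be a flat cylinder. The term of order $N$ in (7) satisfies $P_1+P_2=\beta N$, so different orders are orthogonal. Keeping only $N=1$,
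$$\|U_\delta^{\otimes2}A_\Sigma\|^2\ge|\mu|^2\iint_{\Sigma^2}\langle I_{\Sigma_\delta}(x),I_{\Sigma_\delta}(y)\rangle\,dv_g(x)\,dv_g(y).$$
The double of $\Sigma_\delta$ is a flat torus. The sum over $h$ in (12) is a positive constant times $\sum_{k\in\mathbb Z^2}e^{-\mathsf q(k)+ik\cdot\xi}$, where $\mathsf q$ is a positive definite quadratic form and $\xi\in\mathbb R^2$ depends on $x,y$. By Poisson summation this is strictly positive. By periodicity and compactness it is bounded below uniformly in $\xi$ and $\delta\in[0,1]$.

The integrand is therefore at least $c_0\,d(x,\iota y)^{-\beta^2}$, with $c_0>0$ independent of $\delta$. Measuring $t,t'$ from one boundary circle of $\Sigma$, this is at least
$$c_0\big((t+t'+2\delta)^2+(\theta-\theta')^2\big)^{-\beta^2/2}.$$
For $\beta^2\ge3$ its integral tends to infinity as $\delta\to0$. If $A_\Sigma$ were in $\mathcal H^{\otimes2}$, the norms $\|U_\delta^{\otimes2}A_\Sigma\|$ would stay bounded. ∎

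### Proof of Theorem 2(c)

Here $h$ is constant, and only the $N\ge1$ given by (8) contributes. For this $N$ the phases cancel, so $I^r_\Sigma(x)>0$. Keep $x_2,\dots,x_N$ in small disjoint discs away from the marked points. As $x_1\to z_j$, the limit $I_\Sigma(x)$ is comparable to $d(x_1,z_j)^{\beta\alpha_j}$, which is not integrable. Fatou's lemma gives the divergence. ∎

## 6. Proof of Corollary 3

The operator of a surface is the composition of two Hilbert–Schmidt maps, one given by a tensor power of $B$ and one by $A_\Sigma$. It is therefore trace class. The rules for composition and trace are Theorem 1(c).

In particular $T_t^n=T_{nt}$, and $\operatorname{Tr}T_{nt}$ is the amplitude of a flat torus. By (8) only $N=0$ contributes, so $\operatorname{Tr}T_t^n=\operatorname{Tr}U_t^n$ for all $n\ge1$. The Fredholm determinants $\det(1-zT_t)$ and $\det(1-zU_t)$ thus agree, which proves the statement on eigenvalues.

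For the Jordan block, take the vectors in $\mathcal F$
$$f=e^{-iQc}(|\zeta_1|^2-2)\mathbf 1_{k=0},\qquad f'=e^{i(Q-\beta)c}\mathbf 1_{k=0}.$$
They have the same $H_0$-eigenvalue
$$E=\tfrac12Q^2+2-\tfrac1{12}=\tfrac12(Q-\beta)^2-\tfrac1{12}.$$
Their charges add up to $-\beta$, so only $N=1$ contributes to $B(T_tf,f')=(A_{Y_t},f\otimes f')$.

By (F2), integrating $Z_{Y_t}$ over boundary fields with $k=0$ gives a constant times $e^{t/12}$ times the law of a stationary process. In this process $c_s$ is a Brownian motion on the circle, and the $\zeta_n(s)$ are independent Ornstein–Uhlenbeck processes of rate $n$.

Insert a screening charge at $(s,\theta)$. The zero mode contributes $e^{-sQ^2/2-(t-s)(Q-\beta)^2/2}$. By Gaussian integration by parts, the other modes contribute a positive constant times $-\beta^2e^{-2s}$. The product does not depend on $(s,\theta)$. Integrating over the cylinder gives
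$$B(T_tf,f')=\gamma\,\mu\,t\,e^{-tE}$$
for a constant $\gamma>0$. Hence, for $\mu\neq0$, the function $\sum_{n\ge1}z^nB(T_t^nf,f')$ has a double pole at $z=e^{tE}$. The resolvent of the compact operator $T_t$ then has a pole of order at least two at $e^{-tE}$, so $T_t$ has a nontrivial Jordan block there. ∎
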